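# Completing period maps by nilpotent orbits in all dimensions, and a period map with no weak fan

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deng constructed Kato–Usui type completions for period maps of weight 3 Calabi–Yau type whose degenerations have types I and IV. We prove that every period map with neat monodromy extends, after blowing up boundary strata, to a morphism into a Hausdorff logarithmic manifold of nilpotent orbits. There is no condition on the weight, the Hodge numbers, the degenerations or the dimension. As in Deng's theorem, the target contains only some of the nilpotent orbits of each cone. We also show that such a restriction is necessary: for every finite-index subgroup $\Gamma\subset \mathrm{Sp}_{18}(\mathbb Z)$, some three-parameter period map of Calabi–Yau type into $\Gamma\backslash D$ has no compatible weak fan.

## 1. Introduction

### 1.1 Setting

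Let $D\subset\check D$ be a period domain for a polarized lattice $(V_{\mathbb Z},Q)$. Let $G=\mathrm{Aut}(V,Q)$, with Lie algebra $\mathfrak g$, and let $\Gamma\subset G_{\mathbb Z}$ be a subgroup.

A *cone* is a sharp, closed, rational polyhedral cone of commuting nilpotent elements of $\mathfrak g_{\mathbb R}$. We write $\sigma^\circ$ for its relative interior, $\sigma_{\mathbb R},\sigma_{\mathbb C}$ for its spans, and $\gamma\sigma$ for $\mathrm{Ad}(\gamma)\sigma$.

Let $\mathcal B(\sigma)$ be the set of $F\in\check D$ such that $NF^p\subset F^{p-1}$ for all $N\in\sigma$ and all $p$, and $\exp(i(N_0+\sigma))F\subset D$ for some $N_0\in\sigma$. A *$\sigma$-nilpotent orbit* is a set $Z=\exp(\sigma_{\mathbb C})F\subset\mathcal B(\sigma)$. Call two cones *linked* if
$$\sigma^\circ\cap\tau^\circ\neq\emptyset\quad\text{and}\quad \mathcal B(\sigma)\cap\mathcal B(\tau)\neq\emptyset .$$

A *$\Gamma$-collection* is a set $\Sigma$ of cones, stable under $\Gamma$ and under taking faces, each generated by logarithms of elements of $\Gamma$. It is a *weak fan* if linked members are equal. Let $D_\Sigma$ be the set of pairs $(\sigma,Z)$ with $\sigma\in\Sigma$ and $Z$ a $\sigma$-nilpotent orbit. The topology on $\Gamma\backslash D_\Sigma$ is recalled in §4.

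### 1.2 Previous results

Kato–Usui [KU] and Kato–Nakayama–Usui [KNU] proved that $\Gamma\backslash D_\Sigma$ is a Hausdorff log manifold when $\Gamma$ is neat and $\Sigma$ is a weak fan. Period maps compatible with $\Sigma$ extend to it. The difficulty is to find $\Sigma$. Beyond curves, Hermitian domains and abelian monodromy, the best results I know are these.

- **Deng** [D1] treats weight 3 Calabi–Yau type with degenerations of types I and IV. He imposes the weak fan axiom only on orbits of these types, and obtains a locally analytically constructible target.
- **Deng–Robles** [DR] construct a weak fan when the base is a surface. Dimension at least three is listed as open in [GGR, §1.3].
- **Deng–Tsimerman** [DT] treat all dimensions. They complete the Stein factorization of the period map as an algebraic space, whose boundary points record nilpotent orbits up to finite data. They do not enlarge $\Gamma\backslash D$, and they leave open the completion of the period image itself.
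- **Bakker–Filipazzi–Mauri–Tsimerman** [BFMT] construct a projective Baily–Borel compactification of the image. It records the graded pieces of limit mixed Hodge structures, not the nilpotent orbits.

It is also known that a single *fan* cannot in general serve all period maps of a given type [KNU, §7.3], [D2]. For this reason [KNU, §7.3] conjectures the existence of complete *weak* fans.

### 1.3 New results

**Theorem A.** *Let $\bar S$ be a compact complex manifold and $S$ the complement of a simple normal crossing divisor. Let $\Gamma\subset G_{\mathbb Z}$ be neat, and let $\Phi:S\to\Gamma\backslash D$ be a period map. Then there are*

- *a finite sequence of blow-ups $\bar S'\to\bar S$ along boundary strata,*
- *a $\Gamma$-collection $\Sigma$ of simplicial cones, with finitely many $\Gamma$-orbits, obtained by subdividing the local monodromy cones, and*
- *a $\Gamma$-stable set $\mathcal U$ with $D\subset\mathcal U\subset D_\Sigma$,*

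*with the following properties.*

*(a) $M=\Gamma\backslash\mathcal U$ is open in $\Gamma\backslash D_\Sigma$. With the Kato–Usui charts it is a Hausdorff log manifold, in which $\Gamma\backslash D$ is open and dense.*

*(b) The weak fan axiom holds on $\mathcal U$: if $(\sigma,Z),(\tau,Z')\in\mathcal U$, $\sigma^\circ\cap\tau^\circ\ne\emptyset$ and $Z\cap Z'\neq\emptyset$, then $\sigma=\tau$.*

*(c) $\Phi$ extends to a morphism of log manifolds $\bar\Phi:\bar S'\to M$. A point with monodromy cone $\sigma$ and limit filtration $F$ goes to the class of $(\tau,\exp(\tau_{\mathbb C})F)$ for some $\tau\in\Sigma$ with $\sigma^\circ\subset\tau^\circ$.*

*(d) The image $\bar\Phi(\bar S')$ is a compact complex space. It is an algebraic space if $\bar S$ is projective.*

Here $\Gamma$ may be the monodromy group or any neat group containing it. Theorem A removes all the Hodge-theoretic hypotheses of [D1] and gives a log manifold. Unlike [DR], it holds in every dimension. Unlike [DT], it extends $\Phi$ itself and compactifies its actual image, and the boundary points are exactly $\Gamma$-classes of nilpotent orbits.

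The restriction to $\mathcal U$ is finer than Deng's restriction by degeneration type. The next theorem shows that, in this generality, it can be neither dropped nor replaced by Deng's.

**Theorem B.** *Let $D$ be the weight 3 period domain with Hodge numbers $(1,8,8,1)$ on a unimodular lattice, and let $\Gamma\subset\mathrm{Sp}_{18}(\mathbb Z)$ have finite index. There are a smooth quasi-projective threefold $S$ and a period map $\Phi:S\to\Gamma\backslash D$ with the following property: for no $\Gamma$-stable weak fan $\Sigma$ does $\Phi(S)$ lie in a quasi-compact subset of $\Gamma\backslash D_\Sigma$.*

*In particular, $\Phi$ has no Kato–Nakayama–Usui extension to any compactification of $S$. The same holds for weak fans of restricted type in the sense of [D1].*

So no weak fan serves all period maps of this type, as a complete weak fan is meant to do. Dimension three is minimal (Remark 3.5).

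Two questions are not settled here. In Theorem B the monodromy group has infinite index in $\Gamma$, so the existence of an unrestricted weak fan when $\Gamma$ *equals* the monodromy group remains open. I also do not prove that the space in (d) is projective.

The idea of restricting the nilpotent orbits is Deng's, and the arithmetic input for Theorem A is a finiteness theorem of Deng–Robles. Compatible subdivisions and local Kato–Usui charts also appear in [DT]. The main new steps are Theorem 3.4, the separation argument of §§4–5, and §6.

## 2. Quoted results

Call $\sigma$ a *Hodge cone* if $\mathcal B(\sigma)\neq\emptyset$.

**(H)** ([Sch], [CK, 3.3], [CKS, 4.66].) If $\sigma$ is a Hodge cone, the monodromy weight filtration $W=W(N)$ is the same for all $N\in\sigma^\circ$. Moreover, $F\in\mathcal B(\sigma)$ if and only if $\sigma F^p\subset F^{p-1}$ for all $p$ and $(W,F)$ is a mixed Hodge structure polarized by every $N\in\sigma^\circ$.

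**(DR)** ([DR, Theorem 2.2 and Remark 2.5].) Let $\sigma,\tau$ be cones of any dimension. The elements $\gamma\in G_{\mathbb Z}$ for which $\gamma\tau$ is linked to $\sigma$ lie in finitely many double cosets $Z_\sigma(\mathbb Z)\,\gamma\, Z_\tau(\mathbb Z)$. Here $Z_\sigma$ is the pointwise centralizer of $\sigma$.

**Lemma 2.1.** *Let $\sigma$ be a Hodge cone.*

*(i) Every cone $\tau\subset\sigma$ is a Hodge cone. If $\tau^\circ\subset\sigma^\circ$, then $\mathcal B(\sigma)\subset\mathcal B(\tau)$.*

*(ii) If $\tau\subset\sigma_{\mathbb R}$ is a Hodge cone and $\tau^\circ\cap\sigma^\circ\ne\emptyset$, then $\mathcal B(\sigma)\subset\mathcal B(\tau)$.*

*Proof.* Let $F\in\mathcal B(\sigma)$, with $N_0$ as in the definition.

(i) We have $\exp(iN_0)F\in\mathcal B(\tau)$. If $\tau^\circ\subset\sigma^\circ$, then $\tau$ meets $N_0+\sigma$, so $F\in\mathcal B(\tau)$.

(ii) The two cones have the same $W$, and $\tau$ consists of $(-1,-1)$-morphisms of $(W,F)$. For $N\in\tau^\circ$ the Hodge–Riemann forms on the $N$-primitive parts are nondegenerate, because $W(N)=W$. They vary continuously and are positive for $N\in\tau^\circ\cap\sigma^\circ$. So they are positive on all of $\tau^\circ$, and (H) applies. ∎

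Now let $\sigma$ be generated by logarithms of elements of $\Gamma$. Put $\Gamma_\sigma=\Gamma\cap\exp\sigma_{\mathbb R}$. Let $D_\sigma$ be $D_\Sigma$ for the set of faces of $\sigma$, and put $X_\sigma=\Gamma_\sigma\backslash D_\sigma$.

Let $T_\sigma$ be the affine toric variety of $\sigma$ for the lattice $\log\Gamma_\sigma$. Its points have the form $\mathbf e(z)0_\rho$, where $\mathbf e:\sigma_{\mathbb C}\to\sigma_{\mathbb C}/\log\Gamma_\sigma$ is the map onto the torus and $0_\rho$ is the distinguished point of a face $\rho$. Put
$$E_\sigma=\{(\mathbf e(z)0_\rho,F)\in T_\sigma\times\check D:\ \exp(z)F\in\mathcal B(\rho)\}.$$
It carries the *strong topology*: the finest topology for which every holomorphic map from an analytic space with image in $E_\sigma$ is continuous. We use the following facts from [KU].

**(K1)** (Theorem A.) $E_\sigma$ and $X_\sigma$ are log manifolds, and $X_\sigma$ is Hausdorff. The map
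$$E_\sigma\to X_\sigma,\qquad(\mathbf e(z)0_\rho,F)\mapsto(\rho,\exp(\rho_{\mathbb C}+z)F)$$
is a morphism. For a face $\rho$, the map $X_\rho\to X_\sigma$ is a local isomorphism.

It follows that for rational $N\in\sigma^\circ$ and $F\in\mathcal B(\sigma)$, the point $\exp(iyN)F$ tends to $(\sigma,\exp(\sigma_{\mathbb C})F)$ in $X_\sigma$ as $y\to\infty$. In particular $\Gamma_\sigma\backslash D$ is dense in $X_\sigma$.

**(K2)** (Theorem A, §§7.2–7.3.) Let $D_\sigma^\sharp$ be the space of pairs $(\rho,\exp(i\rho_{\mathbb R})F)$ with $\rho$ a face of $\sigma$ and $F\in\mathcal B(\rho)$. Let $E^\sharp_\sigma\subset E_\sigma$ be the subspace where $z\in i\sigma_{\mathbb R}$. The natural map $E_\sigma^\sharp\to D^\sharp_\sigma$ is continuous and open, and $\Gamma_\sigma\backslash D_\sigma^\sharp\to X_\sigma$ is proper. For a fan $\Xi$, the space $D_\Xi^\sharp$ glued from the $D^\sharp_\rho$, $\rho\in\Xi$, is Hausdorff.

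**(K3)** (5.2.15, 5.4.4, 7.3.2.) There are a proper map $D^\sharp_{\sigma,\mathrm{val}}\to D^\sharp_\sigma$ and a continuous map $D^\sharp_{\sigma,\mathrm{val}}\to D_{\mathrm{SL}(2)}$, both extending the identity of $D$. The space $D_{\mathrm{SL}(2)}$ does not depend on $\sigma$, and $G_{\mathbb Z}$ acts properly on it.

**(K4)** (7.4.3, applied to the stabilizer of $\sigma$.) If $\Gamma$ is neat, the stabilizer in $\Gamma$ of a pair $(\sigma,Z)$ is $\Gamma_\sigma$.

## 3. Compatible subdivisions

Subdividing one cone forces subdivisions of the cones linked to it, and these force further subdivisions. We show that all these requirements can be met at once.

**Lemma 3.1.** *Let $P,\sigma$ be Hodge cones. As $\gamma\in G_{\mathbb Z}$ ranges over the elements with $\dim(\gamma P\cap\sigma)=\dim P$, only finitely many linear maps $\gamma|_{P_{\mathbb R}}$ occur.*

*Proof.* Let $\beta$ be the smallest face of $\sigma$ containing $R=\gamma P\cap\sigma$. Then $R^\circ\subset\gamma P^\circ\cap\beta^\circ$ and $\gamma P\subset\beta_{\mathbb R}$. By Lemma 2.1, $\gamma P$ and $\beta$ are linked. Since $\gamma P\subset\beta_{\mathbb R}$, the map $\gamma|_{P_{\mathbb R}}$ depends only on the double coset $Z_\beta(\mathbb Z)\gamma Z_P(\mathbb Z)$. Apply (DR) to each face $\beta$. ∎

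Let $K$ be the disjoint union of finitely many Hodge cones $\sigma_1,\dots,\sigma_m$. A *move* is a partially defined map of $K$ of the form $\gamma|_P$, where $\gamma\in G_{\mathbb Z}$, $P\subset\sigma_i$ is a cone and $\gamma P\subset\sigma_j$. Moves are equal when they have the same domain and the same values. The composite of two moves, taken on its largest domain, is a move or is empty.

**Proposition 3.2.** *A finite set $\mathcal G$ of moves has only finitely many composites.*

*Proof.* We include the identities of the $\sigma_i$ among the composites. We show by descending induction on $d$ that only finitely many composites have a $d$-dimensional domain.

Let $w=g_r\cdots g_1$ be one, with $g_k\in\mathcal G$. Put $w_k=g_k\cdots g_1$, with $w_0$ an identity. The domains of the $w_k$ decrease. Let $a$ be the first index for which $P=\operatorname{dom}w_a$ has dimension $d$. Either $a=0$, or $w_a=g_aw_{a-1}$ with $w_{a-1}$ covered by the induction hypothesis. So $P$ belongs to a finite set.

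For $k\ge a$, the domain of $w_k$ spans $P_{\mathbb R}$, so $w_k$ extends uniquely to a linear map $L_k$ on $P_{\mathbb R}$. By Lemma 3.1, $L_k$ lies in a finite set depending only on $P$. Finally,
$$\operatorname{dom}w=P\cap\bigcap_{a\le k<r}L_k^{-1}(\operatorname{dom}g_{k+1})$$
is an intersection of members of a finite family, and $w$ is the restriction of $L_r$ to it. ∎

**Proposition 3.3.** *Let $\mathcal W$ be a finite set of moves that contains the identities and is closed under inverses and nonempty composites. Then the $\sigma_i$ have finite rational simplicial subdivisions such that the domain of each $w\in\mathcal W$ is a union of cones, which $w$ maps onto cones of the subdivisions.*

*Proof.* A *polyhedral set* is a finite union of cones in $K$. A map is *PL* if it is rational linear on each of finitely many cones covering its source. The sets $\{wx:w\in\mathcal W\text{ defined at }x\}$ partition $K$ into classes. A set is *invariant* if it is a union of classes, and a map is invariant if it is constant on classes.

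*Step 1. Every invariant polyhedral set $K_0$ has an invariant PL map to a Euclidean space with finite fibres.*

We use induction on $d=\dim K_0$. For $d=0$ take the zero map. For $d>0$, subdivide $K$ so that $K_0$ and all domains of moves in $\mathcal W$ are unions of cones. Let $K_1$ be the union of the images under $\mathcal W$ of the $(d-1)$-skeleton of $K_0$. It is invariant, polyhedral and of smaller dimension. So it has a map $f':K_1\to\mathbb R^a$ as required.

Triangulate $K_0$ so that $K_1$ is a subcomplex on whose cones $f'$ is linear. After a barycentric subdivision, a cone lies in $K_1$ whenever all its rays do. Define $h:K_0\to\mathbb R^a\oplus\mathbb R^b=\mathbb R^c$, linear on each cone, as follows. On $K_1$ put $h=(f',0)$. Send rational generators of the remaining $b$ rays to the standard basis of $\mathbb R^b$. Then $h$ is injective on each cone, so it has finite fibres.

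Choose $c|\mathcal W|$ rational linear forms $\lambda_k$ on $\mathbb R^c$, any $c$ of which are independent. Put
$$f_k(x)=\max\{\lambda_k(h(wx)):\ w\in\mathcal W\text{ defined at }x\}.$$
These functions are invariant.

They are also continuous. Near a point of $K_0\setminus K_1$, the set of moves defined at a point is constant. Suppose instead that $x_n\to x\in K_1$. On any subsequence where one move $w$ attains the maximum, $w$ is defined at $x$, because its domain is closed. So
$$f_k(x_n)\to\lambda_k h(wx)=\lambda_kh(x)=f_k(x),$$
since $h$ is invariant on $K_1$. Being continuous and rational linear on the pieces of a finite polyhedral partition, $f=(f_k)$ is PL.

For each $x$, some $w$ attains the maximum for at least $c$ indices $k$. This move, these indices and $f(x)$ determine $h(wx)$. Hence $f$ has finite fibres.

*Step 2.* Take such an $f$ on $K$. Choose a subdivision of $K$ in which all domains are unions of cones and $f$ is linear, hence injective, on each cone. Choose a complete rational simplicial fan $\Xi$ in the target such that $f(\kappa\cap w^{-1}\kappa')$ is a union of cones of $\Xi$, for all cones $\kappa,\kappa'$ of the subdivision and all $w\in\mathcal W$. The cones
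$$e=\kappa\cap f^{-1}(\delta),\qquad\delta\in\Xi,\quad\delta\subset f(\kappa),$$
form a simplicial subdivision of $K$.

Suppose $e\subset\operatorname{dom}w$. Take $x\in e^\circ$ and a cone $\kappa'$ containing $wx$. Then $f(\kappa\cap w^{-1}\kappa')$ meets $\delta^\circ$, so it contains $\delta$. Thus $we\subset\kappa'$, and invariance of $f$ gives $we=\kappa'\cap f^{-1}(\delta)$. ∎

**Theorem 3.4.** *Let $\mathcal C$ be a $\Gamma$-collection of Hodge cones with finitely many $\Gamma$-orbits. Each $\sigma\in\mathcal C$ has a finite rational simplicial subdivision $\Sigma(\sigma)$ such that:*

*(i) $\Sigma(\gamma\sigma)=\gamma\Sigma(\sigma)$ for $\gamma\in\Gamma$.*

*(ii) If $\sigma,\sigma'$ are linked, $\tau\in\Sigma(\sigma)$, $\tau'\in\Sigma(\sigma')$ and $\tau^\circ\cap\tau'^\circ\ne\emptyset$, then $\tau=\tau'$.*

*(iii) If $\sigma'\subset\sigma$, then $\Sigma(\sigma')\subset\Sigma(\sigma)$.*

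*Proof.* Let $\sigma_1,\dots,\sigma_m$ represent the orbits. Consider two kinds of moves:

- the restriction of $\gamma\in\Gamma$ to $\sigma_i\cap\gamma^{-1}\sigma_j$, whenever $\gamma\sigma_i$ is linked to $\sigma_j$;
- for each face of each $\sigma_j$, one element of $\Gamma$ carrying some $\sigma_i$ onto that face.

A move of the first kind depends only on the double coset of $\gamma$. So by (DR) there are finitely many moves. Apply Proposition 3.2 to them and their inverses, and then apply Proposition 3.3.

The first kind includes the stabilizer of each $\sigma_i$, so (i) consistently defines $\Sigma(\sigma)$ for all $\sigma\in\mathcal C$. If $\sigma,\sigma'$ are linked, then $\sigma\cap\sigma'$ is a union of cones common to both subdivisions. This gives (ii).

The second kind gives (iii) when $\sigma'$ is a face of $\sigma$. In general, $\sigma'$ is linked to the smallest face of $\sigma$ containing it, by Lemma 2.1(i), and (ii) applies. ∎

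**Remark 3.5.** If all cones have dimension at most two, this recovers the weak fan of [DR], for any $\Gamma$. Subdivide each two-dimensional cone of $\bigcup\Sigma(\sigma)$ along all the rays of this collection that it contains. There are finitely many, by Lemma 3.1. No ray is then interior to a two-dimensional cone. Linked two-dimensional cones lie in linked members of $\mathcal C$, by Lemma 2.1(ii), so they coincide by (ii).

## 4. Comparing limits in different charts

Let $\Sigma$ be any $\Gamma$-collection. As in [KU], give $\Gamma\backslash D_\Sigma$ the finest topology making all the maps $\pi_\sigma:X_\sigma\to\Gamma\backslash D_\Sigma$ continuous.

Suppose $\pi_\sigma(a)=\pi_\tau(b)$. Then $a$ and $b$ are represented by some $(\rho,Z)$ and $(\gamma\rho,\gamma Z)$. The local isomorphisms
$$X_\sigma\leftarrow X_\rho\cong X_{\gamma\rho}\to X_\tau\tag{4.1}$$
identify neighbourhoods of $a$ and $b$ over $\Gamma\backslash D_\Sigma$. In particular, **every $\pi_\sigma$ is open**.

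The next lemma needs no fan condition.

**Lemma 4.1.** *Let $\sigma,\tau$ be cones generated by logarithms of elements of $\Gamma$. Let $x_\lambda\in D$ and $\gamma_\lambda\in\Gamma$ be nets such that $x_\lambda\to(\sigma,Z)$ in $X_\sigma$ and $\gamma_\lambda x_\lambda\to(\tau,Z')$ in $X_\tau$. Then there is $\gamma\in\Gamma$ with*
$$\gamma\sigma^\circ\cap\tau^\circ\ne\emptyset,\qquad\gamma Z\cap Z'\neq\emptyset,$$
*and $\gamma_\lambda\in\Gamma_\tau\gamma\Gamma_\sigma$ along a subnet.*

*Proof.* We pass to subnets freely. By (K2), we may modify $x_\lambda$ by elements of $\Gamma_\sigma$, and $\gamma_\lambda$ within its double coset, so that
$$x_\lambda\to(\sigma,Z^\sharp)\text{ in }D^\sharp_\sigma,\qquad \gamma_\lambda x_\lambda\to(\tau,Z'^\sharp)\text{ in }D^\sharp_\tau,$$
with $Z^\sharp\subset Z$ and $Z'^\sharp\subset Z'$. By (K3) we may assume that both nets converge in $D_{\mathrm{SL}(2)}$. The action there is proper, so we may assume that $\gamma_\lambda=\gamma$ is constant. After translating $\sigma$, $Z$ and $x_\lambda$ by $\gamma$, we may take $\gamma=1$.

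Choose a finite rational fan $\Xi$ with support $\sigma\cup\tau$ that subdivides both cones. We claim that a subnet of $x_\lambda$ converges in $D^\sharp_\Xi$ to a point $(\rho,Z_0)$ with $\rho^\circ\subset\sigma^\circ$ and $Z_0\subset Z^\sharp$. The same claim for $\tau$, applied to this subnet, then proves the lemma, because $D^\sharp_\Xi$ is Hausdorff.

By (K2), write $x_\lambda=\exp(iy_\lambda)F_\lambda$ with $(\mathbf e(iy_\lambda),F_\lambda)\to(0_\sigma,F)$ in $E_\sigma^\sharp$ and $F\in Z^\sharp$. The toric modification of $T_\sigma$ given by $\Xi$ is proper. So we may assume
$$\mathbf e(iy_\lambda)\to\mathbf e(iy)0_\rho\quad\text{in }T_\kappa .$$
Here $\kappa\in\Xi$ is a cone of full dimension in $\sigma$, $\rho$ is a face of $\kappa$ with $\rho^\circ\subset\sigma^\circ$, and $y\in\sigma_{\mathbb R}$.

Consider the closed subspace $J=T_\kappa\times_{T_\sigma}E_\sigma$ of $T_\kappa\times E_\sigma$. By Lemma 2.1(i), it maps naturally to $E_\kappa$. This map is continuous. Indeed, $E_\sigma$ is a topological quotient of a disjoint union $\mathcal A$ of analytic spaces mapping holomorphically to it. Quotient maps are preserved by products with locally compact Hausdorff spaces and by restriction over closed sets. So $J$ is a quotient of the analytic space $T_\kappa\times_{T_\sigma}\mathcal A$, which maps continuously to $E_\kappa$ by the definition of the strong topology.

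Thus $(\mathbf e(iy_\lambda),F_\lambda)$ converges in $E^\sharp_\kappa$, and $x_\lambda\to(\rho,\exp(i\rho_{\mathbb R}+iy)F)$. This proves the claim. ∎

## 5. Proof of Theorem A

### 5.1 The cones

Local monodromies are quasi-unipotent and $\Gamma$ is neat, so they are unipotent. Cover $\bar S$ by finitely many coordinate polydiscs in which the boundary is $t_1\cdots t_k=0$. By the nilpotent orbit theorem [Sch], a local lift of $\Phi$ has the form
$$\exp\Big(\sum_{j\le k} z_jN_j\Big)\psi(t),\qquad z_j=\frac{\log t_j}{2\pi i},$$
with $\psi$ holomorphic on the polydisc.

For a point $t$, let $\sigma_t$ be the cone generated by the $N_j$ with $t_j=0$. It is sharp: by [CK], a positive combination of some of the $N_j$ vanishes only if each of them does. The nilpotent orbit theorem also gives
$$F_t:=\exp\Big(\sum_{t_j\neq0}z_jN_j\Big)\psi(t)\in\mathcal B(\sigma_t).$$
The $\Gamma$-translates of the $\sigma_t$ form a $\Gamma$-collection $\mathcal C$ of Hodge cones with finitely many orbits. Apply Theorem 3.4 and put $\Sigma=\bigcup_{\sigma\in\mathcal C}\Sigma(\sigma)$. This is a $\Gamma$-collection with finitely many orbits.

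Call $(\tau,Z)\in D_\Sigma$ *good* if for some $\sigma\in\mathcal C$ we have
$$\tau\in\Sigma(\sigma),\qquad\tau^\circ\subset\sigma^\circ,\qquad Z\subset\mathcal B(\sigma).$$
This notion is $\Gamma$-invariant, and points of $D$ are good. If $(\tau,Z)$ and $(\tau',Z')$ are good, then
$$\tau^\circ\cap\tau'^\circ\ne\emptyset\ \text{ and }\ Z\cap Z'\neq\emptyset\quad\Longrightarrow\quad(\tau,Z)=(\tau',Z').\tag{5.1}$$
Indeed, the corresponding cones $\sigma,\sigma'$ are then linked, and Theorem 3.4(ii) applies.

### 5.2 Local extensions

For each polydisc, choose rational linear inequalities defining the cones of $\Sigma(\sigma_0)$, where $0$ is its centre. Pull them back along $(a_j)\mapsto\sum a_jN_j$. After scaling and extending by zero, we obtain finitely many integral linear forms on the orthant spanned by all boundary components of $\bar S$.

Finitely many star subdivisions along two-dimensional cones make each of these forms $\lambda$ either $\ge0$ or $\le0$ on every cone [DCP]. To see this, repeatedly insert $v+v'$ in a cone $\langle v,v'\rangle$ with $\lambda(v)>0>\lambda(v')$ and $\lambda(v)-\lambda(v')$ maximal. Every new cone of this kind has a smaller difference, so the process stops. Each subdivision corresponds to blowing up the intersection of two boundary components. This defines $\bar S'$.

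Near a point of $\bar S'$ there are coordinates $t'$ with $t_j=u_j\prod_l (t'_l)^{a_{jl}}$ for $j\le k$, where the $u_j$ are units. The lift of $\Phi$ becomes $\exp(\sum z'_lN'_l)\psi'(t')$, where
$$N_l'=\sum_j a_{jl}N_j,\qquad\psi'=\exp\Big(\sum_j\frac{\log u_j}{2\pi i}N_j\Big)\psi .$$
By the sign condition, all the $N'_l$ lie in one cone $\tau\in\Sigma(\sigma_0)$. Since also $\exp N_l'\in\Gamma$, the map $\mathbf e(\sum z'_lN'_l)$ extends to a monomial map $\xi$ into $T_\tau$.

We claim that $(\xi,\psi')$ takes values in $E_\tau$ and defines only good points. Let $t'$ lie over $t$, and define $\sigma'_{t'}$ and $F'_{t'}$ as in §5.1. The formulas above give
$$(\sigma'_{t'})^\circ\subset\sigma_t^\circ,\qquad F'_{t'}\in\exp(\sigma_{t,\mathbb C})F_t\subset\mathcal B(\sigma_t).$$
The point $\xi(t')$ lies in the torus orbit of the face $\rho$ of $\tau$ with $(\sigma'_{t'})^\circ\subset\rho^\circ$. By Theorem 3.4(iii), $\Sigma(\sigma_t)$ is a subfan of $\Sigma(\sigma_0)$. Since $\rho^\circ$ meets $\sigma_t^\circ$, we get $\rho\in\Sigma(\sigma_t)$ and $\rho^\circ\subset\sigma_t^\circ$. Hence $F'_{t'}\in\mathcal B(\rho)$, and $(\rho,\exp(\rho_{\mathbb C})F'_{t'})$ is good. This proves the claim.

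By the definition of the strong topology, $(\xi,\psi')$ is a log morphism into $E_\tau$. It therefore gives a local extension of $\Phi$ into $X_\tau$, of the form stated in (c).

Choose finitely many compact polydiscs on which such extensions are defined and whose interiors cover $\bar S'$. Let $Y\subset\Gamma\backslash D_\Sigma$ be the union of their images. It is quasi-compact and consists of classes of good points.

### 5.3 The log manifold

*Step 1. If $p=(\tau,Z)$ is good, then $\pi_\tau$ is injective near $p$.*

Otherwise there are nets $a_\lambda\ne b_\lambda$ in $X_\tau$, both tending to $p$, with the same images. Use (4.1), the density of $\Gamma_\tau\backslash D$ and the Hausdorff property of $X_\tau$ to move each pair slightly into $\Gamma_\tau\backslash D$. Then $a_\lambda,b_\lambda$ are represented by $x_\lambda$ and $\gamma_\lambda x_\lambda$, with $\gamma_\lambda\notin\Gamma_\tau$.

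Take $\gamma$ from Lemma 4.1. By (5.1), $\gamma p=p$, so $\gamma\in\Gamma_\tau$ by (K4). Then $\gamma_\lambda\in\Gamma_\tau$ along a subnet, a contradiction.

*Step 2. Distinct points of $Y$ have disjoint neighbourhoods. So do a point of $\Gamma\backslash D$ and any other point.*

Suppose the classes of $(\sigma,Z)$ and $(\tau,Z')$ have no disjoint neighbourhoods. The charts are open and $\Gamma\backslash D$ is dense, so there are nets as in Lemma 4.1. If both points are good, (5.1) shows that their classes are equal. If $\sigma=0$, then $0\in\tau^\circ$, so $\tau=0$ and again the classes are equal.

*Step 3. Construction of $M$.*

Let $X'$ be the union of the images of all open subsets of the $X_\tau$ on which $\pi_\tau$ is injective. These images are Hausdorff open sets, and by (4.1) the transition maps are isomorphisms. So $X'$ is a possibly non-Hausdorff log manifold, over which every $\pi_\tau$ is a local isomorphism. By Step 1 it contains $Y$ and $\Gamma\backslash D$.

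Let $R\subset X'\times X'$ be the set of pairs of distinct points without disjoint neighbourhoods. It is closed, being the closure of the diagonal minus the union of the sets $O\times O$ with $O$ open and Hausdorff. By Step 2 it misses $Y\times Y$. Since $Y$ is quasi-compact, the tube lemma gives an open set $O\supset Y$ with $(O\times O)\cap R=\emptyset$. Put
$$M=O\cup(\Gamma\backslash D),$$
and let $\mathcal U$ be its preimage in $D_\Sigma$. By Step 2, $M$ is Hausdorff. This proves (a).

The local extensions of §5.2 take values in $M$ and agree on the dense set $S$. So they glue, which proves (c).

*Proof of (b).* Take a rational $N\in\sigma^\circ\cap\tau^\circ$ and $F\in Z\cap Z'$. The points $x_y=\exp(iyN)F$ converge in $M$ to both classes, so $(\tau,Z')=\gamma(\sigma,Z)$ for some $\gamma\in\Gamma$. Then $x_y$ and $\gamma^{-1}x_y$ have the same limit in $X_\sigma$. By local injectivity they coincide in $X_\sigma$ for large $y$. Since $\Gamma$ acts freely on $D$, we get $\gamma\in\Gamma_\sigma$, so $\tau=\sigma$.

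*Proof of (d).* For fans this is due to Usui [U]. The set $Y=\bar\Phi(\bar S')$ is compact Hausdorff. Near a point of $Y$, the log manifold $M$ has a continuous injection $j$ into an analytic space $\mathcal Z$, with $\mathcal O_M=j^{-1}\mathcal O_{\mathcal Z}$. Let $Y_0\subset Y$ be an open neighbourhood of the point whose closure lies in this chart. Put $\mathcal Z_0=\mathcal Z\setminus j(\overline{Y_0}\setminus Y_0)$.

Then $j$ embeds $Y_0$ as a closed subset of $\mathcal Z_0$, and $\bar\Phi^{-1}(Y_0)\to\mathcal Z_0$ is proper and holomorphic. By Remmert's theorem $j(Y_0)$ is analytic. So $Y$, with the restrictions of sections of $\mathcal O_M$, is a reduced complex space. If $\bar S$ is projective, then $Y$ is the image of a projective manifold. It is therefore Moishezon, and so an algebraic space by Artin's theorem. ∎

## 6. Proof of Theorem B

A weak fan would tile a certain hyperbolic plane by polygons. An edge of large discriminant crosses one of its own $\Gamma$-translates, so all edges have small discriminant. We then find a point that must be a vertex but lies on too few lines of small discriminant.

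### 6.1 The period map

By the congruence subgroup property, $\Gamma$ contains the principal congruence subgroup of some level $q\ge3$. Choose a squarefree integer $d_0>0$, prime to $q$, with a prime factor in every class of $(\mathbb Z/q)^\times$. Choose a prime $\ell>4q^2$ not dividing $d_0$, and put $d=d_0\ell^2$. Let
$$A=\mathbb Z^3,\qquad v^2=\langle v,v\rangle=4ab-dc^2\quad\text{for }v=(a,b,c).$$
This lattice has signature $(1,2)$ and determinant $4d$. Put $C=\{v\in A_{\mathbb R}:v^2>0,\ a>0\}$.

Let $L=A\oplus A^*\oplus\mathbb Zr_0$. Here $A^*=\mathrm{Hom}(A,\mathbb Z)$ is isotropic and pairs naturally with $A$, while $r_0$ is orthogonal to both and $r_0^2=-1$. Then $L$ is unimodular of rank $7$. Let $U=\mathbb Ze\oplus\mathbb Zf$ with $e^2=f^2=0$ and $\langle e,f\rangle=1$. Let $(H,\omega)$ be the polarized $H^1$ of an elliptic curve without complex multiplication. We identify the unimodular symplectic lattice of rank $18$ with
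$$V_{\mathbb Z}=(U\oplus L)\otimes H,\qquad Q=-\langle\ ,\ \rangle\otimes\omega .$$

For $v\in L_{\mathbb C}$ define
$$N_v(x\otimes h)=(\langle x,e\rangle v-\langle x,v\rangle e)\otimes h .$$
These are commuting nilpotent elements of $\mathfrak g_{\mathbb C}$, and $N_v^2(x\otimes h)=-v^2\langle x,e\rangle\, e\otimes h$. We identify $v$ with $N_v$.

Let $A'\subset L_{\mathbb Q}$ be any subspace of signature $(1,2)$, and let $C'$ be a component of its set of positive real vectors. Define $F_{A'}\in\check D$ as follows. On $U\oplus A'$ take $F^2=\mathbb Cf$ and $F^1=f^\perp$, and tensor with $H$. On the orthogonal complement, of dimension $8$, take any polarized Hodge structure of type $(2,1)+(1,2)$.

The line spanned by $f+z-\frac12z^2e$, for $z\in A'_{\mathbb R}+iC'$, runs through the type IV Hermitian domain of $U\oplus A'$. So $\exp(N_z)F_{A'}\in D$ for these $z$, and
$$F_{A'}\in\mathcal B(\tau)\quad\text{for every cone }\tau\subset\overline{C'}\text{ that meets }C'.\tag{6.1}$$
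All these nilpotent orbits have the same Hodge–Deligne numbers. They are of type III, that is, $N^2\neq0=N^3$.

For $A'=A_{\mathbb Q}$, choose the complementary Hodge structure $V'$ so that $\mathrm{Hom}(H(-1),V')=0$, and write $F=F_{A'}$. Let $\mathrm{SO}(U\oplus A)$ act on $V_{\mathbb Q}$, trivially on $V'$. Choose a neat arithmetic subgroup $\Gamma_0$ that preserves the domain $A_{\mathbb R}+iC$ and maps into $\Gamma$. By Baily–Borel,
$$S=\Gamma_0\backslash(A_{\mathbb R}+iC)$$
is a smooth quasi-projective threefold. The map $z\mapsto\exp(N_z)F$ defines the period map $\Phi:S\to\Gamma\backslash D$.

### 6.2 Two arithmetic lemmas

**Lemma 6.1.** *Let $\phi:B\to B'$ be an isometry between primitive nondegenerate sublattices of $L$ of rank at most two. Suppose $\phi(x)\equiv x\pmod{qL}$ for all $x\in B$. Then some $\gamma\in\Gamma$ satisfies $\mathrm{Ad}(\gamma)N_x=N_{\phi(x)}$ for all $x\in B$.*

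*Proof.* Put $\Lambda=L\otimes H$. Let $X,X':B\otimes H\to\Lambda$ be the inclusion and $\phi\otimes1$. They are split injections inducing the same form. It suffices to find $g\in\mathrm{Sp}(\Lambda)$ with $g\equiv1\pmod q$ and $gX=X'$, and to extend it by the identity on $U\otimes H$.

First work over $\mathbb Z_p$. Suppose $X'=X+p^kY$ with $k\ge1$. Then $Q(Xm,Ym')$ is symmetric modulo $p$. So there is a symmetric form $s$ on $\Lambda/p$ with $s(\lambda,Xm)=Q(\lambda,Ym)$. Equivalently, some $\eta\in\mathfrak{sp}(\Lambda/p)$ has $\eta X=Y$ modulo $p$. Since $\mathrm{Sp}$ is smooth, $1+p^k\eta$ lifts to $\mathrm{Sp}(\Lambda\otimes\mathbb Z_p)$. This lift moves $X$ to a map congruent to $X'$ modulo $p^{k+1}$. Iterating gives $g_p\equiv1\pmod{p^k}$ with $g_pX=X'$.

This solves the local problem for $p\mid q$. For other $p$, Witt's theorem over $\mathbb F_p$ reduces it to the case $k=1$.

Witt's theorem also gives $g_0\in\mathrm{Sp}(\Lambda_{\mathbb Q})$ with $g_0X=X'$. The stabilizer $G_X$ of $X$ is the symplectic group of $(B\otimes H)^\perp$. Consider the $k\in G_X(\mathbb A_f)$ for which $g_0k$ is integral and congruent to $1$ modulo $q$. They form an open set, which is nonempty by the local solutions. By strong approximation it contains a rational point $k$. Take $g=g_0k$. ∎

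**Lemma 6.2.** *Every primitive $v\in A$ is carried to a vector with $a\equiv1\pmod q$ by an isometry of $A$ preserving $C$.*

*Proof.* Attach to $v$ the binary form $\varphi(x,y)=ax^2+dcxy+dby^2$, of discriminant $-dv^2$. Let $m\mid d_0$, and let $\alpha,\beta,\mu,\nu$ be integers with $m\alpha\nu-(d/m)\beta\mu=1$. Consider the Atkin–Lehner substitution
$$\varphi\mapsto m^{-1}\varphi(m\alpha x+d\beta y,\ \mu x+m\nu y).$$
It preserves the lattice of forms of this shape, the discriminant and positive definiteness. So it is an isometry of $A$ preserving $C$. The new first coefficient is
$$am\alpha^2+dc\alpha\mu+(d/m)b\mu^2 .$$

For each prime $p\mid q$, the form $\varphi$ is nonzero modulo $p$ at one of $(1,0),(0,1),(1,1)$. By the Chinese remainder theorem there are $\alpha,\mu$ with $\gcd(\alpha,d\mu)=1$ and $\varphi(\alpha,\mu)$ prime to $q$. A substitution with $m=1$ therefore makes $a$ prime to $q$.

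Now choose a prime $m\mid d_0$ with $am\equiv1\pmod q$, and take $\alpha=1$, $\mu=q$. Suitable $\beta,\nu$ exist because $\gcd(m,qd/m)=1$. ∎

### 6.3 The contradiction

Suppose $\Sigma$ is a $\Gamma$-stable weak fan and $\Phi(S)$ lies in a quasi-compact subset of $\Gamma\backslash D_\Sigma$. Finitely many open sets $\pi_\tau(X_\tau)$ cover this subset. Let $\Sigma_0$ consist of the $\Gamma$-translates of the faces of these cones $\tau$. Let $\Sigma_A$ be the set of cones of $\Sigma_0$ contained in $\overline C$.

**Step 1. Every rational $v\in C$ lies in the relative interior of a cone of $\Sigma_A$.**

As $y\to\infty$, the points $\Phi(iyv)$ have a cluster point with cone in $\Sigma_0$. The charts are open, so Lemma 4.1 applies with $\sigma=\mathbb R_{\geq0}v$. It gives $\tau\in\Sigma_0$ with $v\in\tau^\circ$ and $F\in\mathcal B(\tau)$.

Every rational $N\in\tau$ is then a $(-1,-1)$-morphism of the limit mixed Hodge structure. That structure is split over $\mathbb Q$, with pure summands
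$$e\otimes H\cong H,\qquad (A\otimes H(-1))\oplus V',\qquad f\otimes H\cong H(-2).$$
So $N$ kills the first summand and maps each of the others into the preceding one. By our choices of $H$ and $V'$, there is $v'\in A_{\mathbb Q}$ with $N(f\otimes h)=v'\otimes h$. Since $N$ is skew for $Q$, this forces $N=N_{v'}$.

Thus $\tau\subset A_{\mathbb R}$. The weight filtration is constant on $\tau^\circ$, so the quadratic form does not vanish there. Hence $\tau\subset\overline C$.

**Step 2. The rays have bounded norm.**

If $v\in A$ is primitive, then $N_v$ is primitive in $\mathrm{End}(V_{\mathbb Z})$, and $|v^2|$ is the greatest common divisor of the entries of $N_v^2$. Since $\Sigma_0$ has finitely many orbits, the norms $v^2$ of the primitive generators of rays of $\Sigma_A$ have a maximum $n\geq0$.

For a rational plane meeting $C$, let $B$ be its intersection with $A$. Call $\Delta=-\det B>0$ its *discriminant*. A *wall* is a plane spanned by a two-dimensional cone of $\Sigma_A$.

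**Step 3. Every wall has $\Delta<\ell^2\max(n,1)$.**

Let $\tau\in\Sigma_A$ span the wall, and let $u,u'$ be the primitive generators of its rays. Put $k=[B:\mathbb Zu+\mathbb Zu']$. For some $1\le j\le k$, the vector $w=(ju+u')/k\in\tau^\circ$ forms a basis of $B$ together with $u$. From $\langle u,u'\rangle^2=u^2u'^2+k^2\Delta$ we get $\langle u,u'\rangle\le n+k\sqrt\Delta$. Therefore
$$w^2\le 4n+2\sqrt\Delta.\tag{6.2}$$

We claim that $\Delta\le q^2w^2$. Suppose not. Choose $\alpha\in A^*$ with $\alpha(w)=0$ and $\alpha(u)=q$, and put $r=\alpha+r_0\in L$. Then $r^2=-1$. The reflection $s(x)=x+2\langle x,r\rangle r$ of $L$ fixes $w$ and sends $u$ to $u+2qr$. By Lemma 6.1, $s\tau$ is a $\Gamma$-translate of $\tau$, so it belongs to $\Sigma$. It differs from $\tau$, because $r\notin A$.

The projection of $r$ to $B_{\mathbb Q}$ has norm $-q^2w^2/\Delta$. So the component of $r$ orthogonal to $B$ has norm $-1+q^2w^2/\Delta<0$. Hence $A'=B_{\mathbb Q}+\mathbb Qr$ has signature $(1,2)$. Both $\tau$ and $s\tau$ lie in the closure of the component $C'$ containing $w$, and $w$ is interior to both. By (6.1) they are linked. This contradicts the weak fan axiom and proves the claim.

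With (6.2), the claim gives $\Delta\le q^2(4n+2\sqrt\Delta)$. Hence
$$\Delta\le16q^4\max(n,1)<\ell^2\max(n,1).$$

**Step 4. A nonempty connected open subset $\Omega$ of the hyperbolic plane $\mathbb PC$ that meets no wall lies in a three-dimensional cone of $\Sigma_A$.**

The rays of $\Sigma_A$ in $C$ form a discrete subset of $\mathbb PC$, by Step 2. So $\Omega$ contains a rational point that is not one of them. By Step 1 this point is interior to a cone of $\Sigma_A$, which must have dimension three. The boundary of that cone lies in walls, so the cone contains $\Omega$.

We also need that the walls are locally finite in $\mathbb PC$. Write a wall as $\ker\alpha$ with $\alpha\in A^*$ primitive, and let $\alpha^\vee\in A_{\mathbb Q}$ represent $\alpha$. Then
$$(\alpha^\vee)^2=-\Delta/4d,\tag{6.3}$$
which is bounded by Step 3. If the wall passes through $x\in C$, then $\alpha^\vee$ lies in the negative definite space $x^\perp$. So only finitely many $\alpha$ occur for $x$ in a compact set.

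**Step 5. The case $n\ge1$ is impossible.**

Let $v=(a,b,c)$ be a primitive generator of a ray of $\Sigma_A$, with $v^2=n$. Changing coordinates on $A$ by Lemma 6.2, assume $a\equiv1\pmod q$. Then $v'=(1,ab,c)$ is primitive, has norm $n$, and is congruent to $v$ modulo $q$. By Lemma 6.1 it also spans a ray of $\Sigma_A$.

The lattice of any rational plane through $v'$ has a basis $v'$, $t=(0,b',c')$. Its discriminant is
$$\Delta=\langle v',t\rangle^2+ndc'^2 .$$
If $c'\ne0$, this is at least $n\ell^2$. So by Step 3, at most one wall passes through $v'$.

By local finiteness, some small open half-disc centred at $v'$ meets no wall. By Step 4, $v'$ lies in a three-dimensional cone $\tau\in\Sigma_A$. It does not span an extreme ray of $\tau$, since it would then lie on two walls. So $v'$ is interior to a face of $\tau$ of dimension two or three. By (6.1), this face is linked to the ray through $v'$. This contradicts the weak fan axiom.

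**Step 6. The case $n=0$ is impossible.**

The vector $u=(\ell,\ell d_0,2)\in\overline C$ is primitive and isotropic, and $\langle u,A\rangle\subset\ell\mathbb Z$. A rational plane through $u$ that meets $C$ has a lattice basis $u,t$, so its discriminant is $\langle u,t\rangle^2\geq\ell^2$. By Step 3, no wall contains $u$.

Let $x\in C$ lie on a wall $\ker\alpha$, with $x^2=1$. The projection of $u$ to $x^\perp$ has norm $-\langle u,x\rangle^2$. The Cauchy–Schwarz inequality in $x^\perp$, together with (6.3) and Step 3, gives
$$1\le\alpha(u)^2\le\frac{\Delta}{4d}\langle u,x\rangle^2<\langle u,x\rangle^2 .$$
So the horodisc $\Omega=\{[x]\in\mathbb PC:\langle u,x\rangle^2<x^2\}$ meets no wall.

By Step 4, $\Omega$ lies in a convex polygon inside the closed disc $\mathbb P\overline C$. This polygon contains the boundary point $[u]$, which must be one of its corners. But $\Omega$ is the interior of a smooth conic through $[u]$, so it does not fit in a corner at $[u]$. This is a contradiction.

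Steps 5 and 6 prove the theorem for weak fans.

Finally, suppose $\Phi$ extends using a weak fan of restricted type. The cluster points in Step 1 have the degeneration type of (6.1), so that type must be allowed. We applied the weak fan axiom only to orbits of that type, so the same contradiction follows. ∎
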